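\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\noindent{\bf Proof:} }{\hfill$\Box$\medskip}

\begin{document}

\title{Embedded Bryant surfaces of any genus with prescribed ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

One of the first things to ask about a class of complete embedded surfaces of constant mean curvature is which topologies occur in it. For minimal surfaces in $\R^3$, three ends are enough to carry any positive genus \cite{HM}. For nonzero mean curvature in $\R^3$, gluing constructions, beginning with \cite{Kap}, give examples of many topological types.

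\medskip

This paper is about Bryant surfaces, that is, surfaces of constant mean curvature $1$ in $\HH^3$ \cite{Bry}. Throughout, embedded means properly embedded. P. Collin, L. Hauswirth and H. Rosenberg \cite{CHR} proved that an embedded Bryant surface of finite topology has finite total curvature, that its ends are regular (the hyperbolic Gauss map extends to the punctures), and that each end converges to one point of $\del\HH^3$. Unless the surface is a horosphere, each end is asymptotic to an end of a catenoid cousin. Many immersed examples come from Bryant's representation \cite{RUY}, including examples of genus one with two ends \cite{RS} and of any positive genus with three ends \cite{CS}. Those of \cite{RS} and \cite{CS} are not embedded.

\begin{definition}
We denote by ${\cal M}^u_{g,n}$ the space of complete, connected, embedded Bryant surfaces of genus $g$ with $n$ regular ends. Given distinct points $p_1,\dots,p_n\in\del\HH^3$, the marked space ${\cal M}^m_{g,(p_i)}$ consists of those whose ends are at these points.
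\end{definition}

F. Pacard and F. Pimentel \cite{PP} asked for which $(g,n)$ the space ${\cal M}^u_{g,n}$ is nonempty. They joined tangent horospheres by small necks, a construction suggested in \cite{CHR}, and obtained examples for $g=0$ and for $1\le g\le 2n-5$. The best result known to us is due to M. Traizet \cite{Tra}, who used better horosphere packings to reach genus $3n-O(\sqrt n)$. He also proved that $n\ge5$ horospheres in a packing have at most $5n-16$ tangencies, so that this method cannot go beyond genus $4n-15$. With three ends it stops at genus $1$. We answer the question completely.

\begin{theorem}\label{th:1}
Let $g\ge0$ and $n\ge1$. The space ${\cal M}^u_{g,n}$ is nonempty if and only if $g=0$ or $n\ge3$.
\end{theorem}

In particular, the genus of an embedded Bryant surface is not bounded in terms of its number of ends. The restriction for $n\le2$ is classical \cite{LR}; what is new is the existence.

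\medskip

The second question of \cite{PP} is for which genera and which sets of points the marked space is nonempty. It is shown there that any $n\ge3$ points can be prescribed when $g\le1$. We remove the restriction on the genus.

\begin{theorem}\label{th:2}
For every $g\ge0$, every $n\ge3$ and all distinct points $p_1,\dots,p_n\in\del\HH^3$, the space ${\cal M}^m_{g,(p_i)}$ is nonempty.
\end{theorem}

Let us explain where the handles come from. Small necks between two nearby sheets attract each other, and each neck is also pushed in the direction in which the gap between the sheets decreases. Between two horospheres the gap is convex, so there is room for only one neck. However, there is one embedded catenoid cousin which a horosphere touches from outside with a gap vanishing to fourth order along the meridian. For a slightly thinner catenoid cousin, the gap has a very shallow local maximum along the meridian. This pushes necks apart, and any number $N$ of them can rest in equilibrium, near the rescaled zeros of the $N$-th Hermite polynomial. For necks of size $\e$ the gap only needs to dip by $O(\e)$ on either side of this maximum, while the sheets are at a distance of order $\e\log(1/\e)$. Hence the surface remains embedded.

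\medskip

Several tools are borrowed. The separation of the pieces by $\e\log(1/\e)$ and the treatment of the ends follow \cite{PP}; see also \cite{MPP}. Matching Green's functions with catenoids, and solving modulo a finite dimensional space, follows the linearized doubling method of N. Kapouleas \cite{Kap2,KM}. The forces between necks are those of Traizet \cite{Tra0}, and we compute them with the flux of \cite{KKMS}. The equilibrium property of Hermite zeros is due to Stieltjes, and it was used for helicoidal minimal surfaces in \cite{TW}. The new ingredient is the degenerate contact. Apart from standard elliptic theory, we give the whole construction.

\section{Preliminaries}

\subsection{Graphs and flux}

In the upper half space $\{(x,z)\in\R^2\times\R: z>0\}$ we put $t=\log z$, so that the metric is $e^{-2t}dx^2+dt^2$. We call $(x,t)$ a \emph{chart at} $p\in\del\HH^3$ if $p$ is the point at infinity. The horoballs at $p$ are then the sets $\{t\ge c\}$. We identify $\R^2$ with $\mathbb C$. The symbols $\nabla$, $\mathrm{div}$ and $\Delta$ are Euclidean in $x$, and we write $\del_a=\del/\del x_a$ and $\varphi_a=\del_a\varphi$ for $a=1,2$.

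For the upward normal, the mean curvature $H$ of a graph $t=\varphi(x)$ satisfies
\begin{equation}\label{eq:graph}
2e^{-2\varphi}(H-1)=\mathrm{div}\,\frac{\nabla\varphi}{W}+\frac{e^{2\varphi}|\nabla\varphi|^4}{W(1+W)^2},
\qquad W=\sqrt{1+e^{2\varphi}|\nabla\varphi|^2}.
\end{equation}
The equation $H=1$ for the upward $(+)$ or downward $(-)$ normal is the Euler--Lagrange equation of
\[
F^\pm(t,q)=e^{-2t}\Big(\sqrt{1+e^{2t}|q|^2}\mp1\Big),\qquad q\in\R^2 .
\]
Given a circle $\gamma\subset\R^2$ with outer normal $\mathbf n$, we define the flux
\[
\Phi^\pm_a(\varphi)=\oint_\gamma\Big(F^\pm(\varphi,\nabla\varphi)\,\mathbf n_a-\varphi_a\,F^\pm_q(\varphi,\nabla\varphi)\cdot\mathbf n\Big).
\]

\begin{lemma}\label{le:flux}
Let $\Sigma$ be a compact surface with unit normal $\nu$. Assume that near each boundary curve it is a graph over an inner collar of $\gamma$. Then $\int_\Sigma2(H-1)\langle\del_a,\nu\rangle$ is the sum of the fluxes $\Phi_a^\pm$ of these graphs, each sign being given by the direction of $\nu$.
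\end{lemma}

\begin{proof}
Since $\del_a$ is a Killing field, $\int_\Sigma2H\langle\del_a,\nu\rangle$ is the boundary integral of its conormal component. Each curve contributes $\oint(e^{-2\varphi}W\mathbf n_a-\varphi_a\del_{\mathbf n}\varphi/W)$. The contraction of $2\del_1$ with the volume form is $d(e^{-2t}dx_2)$, and similarly for $\del_2$. So each curve contributes $\pm\oint e^{-2\varphi}\mathbf n_a$ to $\int_\Sigma2\langle\del_a,\nu\rangle$.
\end{proof}

\subsection{The critical catenoid cousin}

The embedded catenoid cousins $C_\ell$, $0<\ell<1$, with ends at $0$ and $\infty$, are given up to dilation by
\[
z=\frac{4\ell\,e^s}{(1+\ell)^2e^{\ell s}+(1-\ell)^2e^{-\ell s}},\qquad
x=A\,z\cosh(\ell s)\,e^{i\theta},\qquad A=\frac{1-\ell^2}{2\ell}
\]
(see \cite{Bry} or \cite[\S2.1]{PP}). The surface is invariant under inversion in the unit sphere, which contains its waist $\{s=0\}$. Its end at $\infty$ is a graph
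\begin{equation}\label{eq:end}
t=(1-\ell)\log|x|+c+O(|x|^{-2\ell}),\qquad\mbox{on which}\quad s=\log|x|+c'+O(|x|^{-2\ell}).
\end{equation}
It bounds a solid containing the axis, and $H=1$ for the normal pointing into this solid. The induced metric is $A^2\cosh^2(\ell s)(ds^2+d\theta^2)$. The principal curvatures along the meridians and the parallels are respectively
\begin{equation}\label{eq:curv}
1-\frac{K}{\cosh^2(\ell s)},\qquad 1+\frac{K}{\cosh^2(\ell s)},\qquad\mbox{where}\quad K=\frac{2\ell^2}{1-\ell^2}.
\end{equation}
Hence the Jacobi operator $L=\Delta_{C_\ell}+|\mathrm{II}|^2-2$ is given by
\begin{equation}\label{eq:jac}
A^2\cosh^2(\ell s)\,L=\del_s^2+\del_\theta^2+\frac{2\ell^2}{\cosh^2(\ell s)} .
\end{equation}
The value of interest is $\ell_*=1/\sqrt2$. There $K=2$, and the meridian has curvature $-1$ at the waist.

\begin{lemma}\label{le:contact}
Let $\ell$ be close to $\ell_*$, and let $(x,t)$ be a chart at a point $e^{i\theta_0}$ of the unit circle. The maximum of $t$ on $C_\ell$ exceeds its value at the point $(s,\theta)=(0,\theta_0)$ by $O((\ell-\ell_*)^2)$.
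\end{lemma}

\begin{proof}
Take $\theta_0=0$. In the original coordinates, the function $e^{-t}$ of the new chart is a constant multiple of $B=(|x-1|^2+z^2)/2z$. On $C_\ell$,
\[
B=\frac{(1+\ell)^2\cosh((1-\ell)s)+(1-\ell)^2\cosh((1+\ell)s)}{4\ell}-A\cosh(\ell s)\cos\theta .
\]
Thus $B(s,\theta)\ge B(s,0)$ and $B(0,0)=\ell$. For $k\ge1$, the coefficient of $s^{2k}/(2k)!$ in $B(s,0)$ is
\[
\frac A2\Big((1-\ell^2)\big((1-\ell)^{2k-2}+(1+\ell)^{2k-2}\big)-2\ell^{2k}\Big)\ \ge\ A\,(1-\ell^2-\ell^{2k}).
\]
For $k\ge2$ and $\ell$ close to $\ell_*$, this is at least $A/5$. Therefore
\[
B\ge\ell+A\Big(\frac{1-2\ell^2}{2}s^2+\frac{s^4}{120}\Big)\ge\ell-C(\ell-\ell_*)^2 ,
\]
which gives the result.
\end{proof}

\section{Preparing the construction}

We fix $g\ge0$, $n\ge3$ and the points $p_i$. After an isometry, $p_1=0$, $p_2=\infty$ and $|p_3|=1$. There is one small parameter $\delta>0$, and we set
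\[
\e=\delta^4,\qquad h=8\,\e\log(1/\delta).
\]
We write $O_*(b)$ for a quantity bounded by $C_\kappa\delta^{-\kappa}b$ for every $\kappa>0$. This notation absorbs powers of $\log\delta$. Constants may depend on $g$ and the $p_i$, but not on $\delta$ or on the neck parameters introduced below.

\medskip

{\bf The pieces:} Let $\Lambda$ be a large constant, depending only on $g$, which is fixed in Lemma~\ref{le:zero}. Define $\ell$ by $K=2+\Lambda\delta^2$. Let $S_2=C_\ell$ and let $\Omega_2$ be the closed solid it bounds. For $i=3,\dots,n$ in turn, let $\Omega_i$ be the closed horoball at $p_i$ whose distance from $\Omega_2\cup\dots\cup\Omega_{i-1}$ is $h$, and let $S_i=\del\Omega_i$. This makes sense because, in a chart at $p_i$, the earlier solids are bounded subsets of the upper half space, so $t$ attains a maximum on their union. Choose $i'<i$ with $\mathrm{dist}(\Omega_i,\Omega_{i'})=h$.

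We call $S_2,\dots,S_n$ the \emph{pieces}, and orient them by the normal $\nu$ pointing into the solids. Any two pieces are at distance at least $h$. The $n-2$ pairs $(S_i,S_{i'})$ are called the \emph{junctions}. They are the edges of a tree. As $\delta\to0$, the solids converge to the solids defined in the same way for $\delta=h=0$, which have disjoint interiors. From now on $\delta$ tends to $0$ along a sequence on which the tree is constant.

\medskip

{\bf The junctions:} The junction $(S_i,S_{i'})$ is called \emph{degenerate} if $i'=2$ and $|p_i|=1$. In particular $(S_3,S_2)$ is degenerate. For each junction we use a chart at $p_i$ in which $S_i=\{t=0\}$, so that the maximum of $t$ on $S_{i'}$ is $-h$. In the degenerate case we put $x=0$ at the waist point of Lemma~\ref{le:contact}, with the $x_1$ axis along the meridian. Otherwise we put $x=0$ at a point where the maximum is attained. After passing to a subsequence, these charts converge.

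Near $x=0$, the piece $S_{i'}$ is a graph $t=\psi(x)$ with $\Omega_{i'}$ below it. The functions $\psi$ converge smoothly as $\delta\to0$. By Lemma~\ref{le:contact},
\begin{equation}\label{eq:psi}
\psi\le-h,\qquad\psi(0)=-h+O(\e),\qquad\nabla\psi(0)=0 .
\end{equation}
The principal curvatures of $S_{i'}$ at $x=0$ are the eigenvalues of $-I-e^{2\psi}\nabla^2\psi$.

At a nondegenerate junction, the limit $Q$ of $\nabla^2\psi(0)$ is negative definite. This is clear if $S_{i'}$ is a horosphere. If $i'=2$ it follows from (\ref{eq:curv}), unless the limit contact point is on the waist. In that case the normal geodesic lies in the unit sphere and $|p_i|=1$, which is excluded.

At a degenerate junction, $\psi$ is even in $x_1$ and in $x_2$. By (\ref{eq:curv}) and Taylor's formula, for bounded $X,Y$ we have
\begin{equation}\label{eq:taylor}
\begin{aligned}
\psi_1(\delta X,\delta^2Y)&=\delta^3(\Lambda X-\beta X^3)+O(\delta^5),\\
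\psi_2(\delta X,\delta^2Y)&=-4\delta^2Y+O(\delta^4).
\end{aligned}
\end{equation}
Here $\beta$ is a constant determined by $C_{\ell_*}$ alone. Its value is not needed.

In the limit, the two solids of a junction are tangent at the origin of its chart. No third solid contains this point, since the solids are smooth and have disjoint interiors. We can therefore fix a small $r_*>0$ such that the \emph{boxes} $\{|x|<r_*,\,|t|<r_*\}$ of the junctions stay a definite distance from each other, and from all pieces but their own two. Each box meets its two pieces in the graphs of $0$ and $\psi$ over the disc $D=\{|x|<r_*\}$. We call these graphs the upper $(+)$ and lower $(-)$ \emph{sheets}.

\medskip

{\bf The neck parameters:} We put $g+1$ necks at the junction $(S_3,S_2)$ and one neck at every other junction. Necks are indexed by $j$, and $k\sim j$ means that $k\ne j$ is a neck of the same junction. Neck $j$ has size $\tau_j$ and position $\mathbf x_j\in D$, where
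\[
\tau_j=\e\sigma_j,\qquad
\mathbf x_j=\begin{cases}(\delta X_j,\delta^2Y_j)&\mbox{at a degenerate junction,}\\
(\delta^2X_j,\delta^2Y_j)&\mbox{otherwise.}\end{cases}
\]
Let $\xi=(\sigma_j,X_j,Y_j)_j$. Define a map $\cF_0(\xi)$ with three components for each neck. The first is
\[
4-4\sigma_j-\sum_{k\sim j}\sigma_k .
\]
The other two form the vector $-Q\,(X_j,Y_j)^T$ at a nondegenerate junction, and
\[
\Big(-\Lambda X_j+\beta X_j^3+\sum_{k\sim j}\frac{2\sigma_k}{X_j-X_k}\ ,\ \ 4Y_j\Big)
\]
at a degenerate one.

\begin{lemma}\label{le:zero}
If $\Lambda$ is large enough, depending only on $g$, then $\cF_0$ has a zero with invertible differential, at which $\sigma_j>0$ and $X_j\ne X_k$ for $k\sim j$.
\end{lemma}

\begin{proof}
The junctions decouple and the system is triangular. At a junction with $N$ necks, the first components form an invertible linear system, with solution $\sigma_j=\sigma:=4/(N+3)$. Only the equations for the $X_j$ at a degenerate junction need an argument. With $X_j=(2\sigma/\Lambda)^{1/2}\zeta_j$, they read
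\[
\zeta_j-\sum_{k\sim j}\frac1{\zeta_j-\zeta_k}=\frac{2\sigma\beta}{\Lambda^2}\,\zeta_j^3 .
\]
The left side is the gradient of $\frac12\sum\zeta_j^2-\sum_{j<k}\log(\zeta_k-\zeta_j)$. On $\{\zeta_1<\dots<\zeta_N\}$ this function is proper, is bounded below and has Hessian at least $I$. So it has a nondegenerate minimum (at the zeros of the Hermite polynomial). The implicit function theorem gives the result for large $\Lambda$.
\end{proof}

We fix such a $\Lambda$ and a small closed ball $\cB$ about this zero, which contains no other zero and on which the inequalities of the lemma persist. From now on $\xi\in\cB$. Then $\tau_j$ is comparable to $\e$, the distance $|\mathbf x_j-\mathbf x_k|$ is comparable to $\delta$ for $k\sim j$, and
\begin{equation}\label{eq:psij}
\psi(\mathbf x_j)=-h+O(\e),\qquad\nabla\psi(\mathbf x_j)=O(\delta^2).
\end{equation}

{\bf Strategy:} We bend the pieces by Green's functions (\S4) and join them by catenoids. We then solve $H=1$ modulo three functions per neck (\S5). The remaining finite dimensional equation converges to $\cF_0=0$ (\S6). Embeddedness is checked last (\S7). Three radii are used about each neck:
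\[
\e\ \ll\ \rho'=\delta^{7/2}\ \ll\ \rho=\delta^3\ \ll\ r_0=\delta^{3/2}\ \ll\ \delta .
\]
We fix a smooth cutoff function $0\le\chi\le1$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\section{Surfaces close to a horosphere or a catenoid cousin}

\subsection{Function spaces and the Jacobi operator}

Let $S$ be a piece. Each end of $S$ is a graph $t=\varphi_0(x)$ over $\{|x|\ge R_0\}$ in a chart at its limit point. Here $\varphi_0$ is $0$ or is given by (\ref{eq:end}), and $R_0$ is fixed so large that the ends stay away from the boxes.

Choose a smooth vector field $V$ along $S$ with $\langle V,\nu\rangle\ge c>0$. We require that $V=\del_t$ on the ends, that $V=\pm\del_t$ on the upper and lower sheets (each in its own chart), and that $V$ converges as $\delta\to0$. Let $S[u]$ be the surface parameterized by $\exp(uV)$. On an end it is the graph of $\varphi_0+u$. On an upper or lower sheet it is the graph of $u$ or of $\psi-u$.

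Fix $\alpha\in(0,1)$. On an end, let $C^{k,\alpha}_\mu$ be the space with norm
\[
\sup_{R\ge R_0}R^{-\mu}\|v(R\,\cdot)\|_{C^{k,\alpha}(1\le|x|\le2)}.
\]

\begin{definition}
The space $\cX(S)$ consists of the $u\in C^{2,\alpha}_{loc}(S)$ which on each end have the form $a\log|x|+b+v$ with $a,b\in\R$ and $v\in C^{2,\alpha}_{-1/2}$. The space $\cY(S)$ consists of the $f\in C^{0,\alpha}_{loc}(S)$ with $e^{-2\varphi_0}f\in C^{0,\alpha}_{-5/2}$ on each end. Both carry the obvious norms.
\end{definition}

Let $\eta$ be a cutoff function equal to $1$ on the ends and to $0$ in the boxes, and put
\[
\cH_S(u)=2e^{-2\eta u}\big(H(S[u])-1\big).
\]
Its linearization at $0$ is $\cL_Su=L(\langle V,\nu\rangle u)$, where $L$ is the Jacobi operator of $S$.

\begin{proposition}\label{pr:outer}
The map $\cH_S:\cX(S)\to\cY(S)$ is smooth near $0$, and $\cL_S$ has a bounded right inverse $\cR_0$. All bounds are uniform in $\delta$.
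\end{proposition}

\begin{proof}
On an end, $e^{-2\varphi_0}\cH_S(u)$ is the right side of (\ref{eq:graph}) for $\varphi=\varphi_0+u$. For small $u$, we have $\varphi=\mu\log|x|+b+O(|x|^{-1/2})$ with $\mu<1/2$, because $1-\ell_*<1/2$. The right side of (\ref{eq:graph}) is $\Delta\varphi$ plus terms of the types $e^{2\varphi}(\nabla\varphi)^2\nabla^2\varphi$ and $e^{2\varphi}(\nabla\varphi)^4$, whose coefficients are smooth functions of $e^\varphi\nabla\varphi$. These terms are $O(|x|^{-3})$, and differentiating them in $\mu$ only produces powers of $\log|x|$. This proves smoothness.

On a horosphere, $L$ is the flat Laplacian, and the Newtonian potential gives a right inverse. On $C_\ell$, we have $A\cosh(\ell s)=|x|e^{-\varphi_0}$ and $\langle V,\nu\rangle=1+O(|x|^{-2\ell})$ on the ends. By (\ref{eq:end}) and (\ref{eq:jac}), it is therefore enough to solve
\[
\Big(\del_s^2+\del_\theta^2+\frac{2\ell^2}{\cosh^2(\ell s)}\Big)w=f,\qquad f=O(e^{-|s|/2}),
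\]
with $w=a_\pm s+b_\pm+O(e^{-|s|/2})$ as $s\to\pm\infty$.

For the average in $\theta$, use variation of constants with the solutions $\tanh(\ell s)$ and $1-\ell s\tanh(\ell s)$. Next, the operator $-\del_s^2-2\ell^2/\cosh^2(\ell s)$ has ground state $1/\cosh(\ell s)$, with eigenvalue $-\ell^2$. So on functions of zero average in $\theta$, our operator is at most $-(1-\ell^2)$. This gives a solution in $H^2$, hence a bounded one. Since $2\ell>1/2$, it satisfies $(\del_s^2+\del_\theta^2)w=O(e^{-|s|/2})$. On functions of zero average, the Green's kernel of $\del_s^2+\del_\theta^2$ decays like $e^{-|s|}$, so $w=O(e^{-|s|/2})$. Schauder estimates control the derivatives.
\end{proof}

We need a variant for data which are large near the necks. We may assume that $r_*$ is so small that the Dirichlet problem for $\cL_S$ is uniquely solvable on each sheet. Given $f$, solve $\cL_Sw=f$ on each sheet of $S$ with $w=0$ on $\del D$. With $\chi_*=\chi(3|x|/r_*)$, put
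\[
\cR f=\chi_*w+\cR_0\big(f-\cL_S(\chi_*w)\big).
\]
This is again a right inverse. Let $\|f\|'$ be the $\cY$ norm of $f$ outside the discs $\{|x|<r_*/4\}$. The argument of $\cR_0$ vanishes on $\{|x|<r_*/3\}$, and $W^{2,p}\subset C^0$ for $p>1$. So $L^p$ and Schauder estimates give, for every $p\in(1,\infty)$,
\begin{equation}\label{eq:Lp}
\|w\|_{W^{2,p}}+\|\cR f-\chi_*w\|_{\cX(S)}\le C_p\big(\|f\|_{L^p(\mathrm{sheets})}+\|f\|'\big).
\end{equation}
This also defines $\cR f$ whenever the right side is finite.

\subsection{Green's functions}

Let $j$ be a neck at a junction involving $S$, and let $d_j$ be the intrinsic distance on $S$ to the point over $\mathbf x_j$. Put $\tilde\Gamma_j=\chi_*\log d_j/\langle V,\nu\rangle$ on that sheet, and $\tilde\Gamma_j=0$ elsewhere. Off the pole, $f_j:=\cL_S\tilde\Gamma_j$ is $O(1+|\log d_j|)$, so it is bounded in every $L^p$, $p<\infty$. Then $\Gamma_j=\tilde\Gamma_j-\cR f_j$ solves $\cL_S\Gamma_j=0$ off the pole, and $\cR f_j$ is bounded in $C^1$ on the sheets by (\ref{eq:Lp}). We define
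\[
u_S=\sum_j\tau_j\Gamma_j ,
\]
the sum running over all necks at junctions involving $S$. Outside the boxes, the $\cX$ norm of $u_S$ is $O(\e)$.

Consider a junction, and write $u_+$ and $u_-$ for the functions $u_S$ on its two sheets. On both sheets, $d_j/|x-\mathbf x_j|$ and $\langle V,\nu\rangle$ are $1+O(\delta^2+|x|^2)$. Hence, at the points of $D$ at distance at least $\e$ from the $\mathbf x_k$,
\begin{equation}\label{eq:rough}
u_\pm=\sum_k\tau_k\log|x-\mathbf x_k|+O(\e),
\end{equation}
where $k$ runs over the necks of the junction. Where $|x|=O(\delta)$, the remainder is a constant plus $O_*(\e\delta)$. Put $y=x-\mathbf x_j$, and expand the terms $k\sim j$ to first order in $y$, with error $O(\e|y|^2/\delta^2)$. For $\e\le|y|\le4r_0$ we find
\begin{equation}\label{eq:fine}
u_\pm=\tau_j\log|y|+c_j^\pm+E_j\cdot y+O_*(\delta^5).
\end{equation}
Here $c_j^\pm$ is the value of $u_\pm-\tau_j\tilde\Gamma_j$ at $\mathbf x_j$, and
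\begin{equation}\label{eq:cE}
c_j^\pm=\sum_{k\sim j}\tau_k\log\delta+O(\e),\qquad
E_j=\sum_{k\sim j}\tau_k\frac{\mathbf x_j-\mathbf x_k}{|\mathbf x_j-\mathbf x_k|^2}=O(\delta^3).
\end{equation}
In this region $|y|^2(\cL_S-\Delta)$ has coefficients $O(\delta^2)$ as an operator in $|y|\nabla$. By Schauder estimates, the bound on the remainder in (\ref{eq:fine}) therefore also holds for its derivatives $|y|^k\nabla^k$ when $2\e\le|y|\le2r_0$.

\section{Surfaces close to the connected sum}

\subsection{The approximate solution}

In a box, let $r$ be the distance from $x$ to the nearest $\mathbf x_j$. Outside the boxes, let $r=1$. We write $\chi_b=\chi(r/b)$. For each neck, set
\[
t_j=\frac{c_j^+-c_j^-+\psi(\mathbf x_j)}2,\qquad
m_j=\frac{c_j^++c_j^--\psi(\mathbf x_j)}2-\tau_j\log\frac2{\tau_j}.
\]
By (\ref{eq:psij}) and (\ref{eq:cE}), $t_j=O_*(\e)$ and
\begin{equation}\label{eq:m}
m_j=\e\log(1/\delta)\Big(4-4\sigma_j-\sum_{k\sim j}\sigma_k\Big)+O(\e).
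\end{equation}
Let $\cC_j$ be the Euclidean catenoid
\[
(x,t)=(\mathbf x_j+\tau_j\cosh s\;e^{i\theta},\ t_j+\tau_js).
\]
Its two halves are the graphs of $t_j\pm\tau_j\log(2r/\tau_j)+O(\tau_j^3/r^2)$. By (\ref{eq:psij}) and (\ref{eq:fine}), for $\rho\le r\le4\rho$ the functions $u_+$ and $\psi-u_-$ differ from these by
\begin{equation}\label{eq:match}
\pm m_j+O_*(\delta^5),
\end{equation}
and the remainder bound holds for the derivatives $r^k\nabla^k$ too.

We define $M=M_\xi$ to be the union of the surfaces $S[u_S]$ for $r\ge2\rho$ and of the $\cC_j$ for $r\le\rho$, the graphing functions being interpolated by $\chi_\rho$ in between. The orientations of the pieces extend to $M$, with the normal of each neck pointing toward its axis. There are $n-1$ pieces of genus $0$ and $n-2+g$ necks, so $M$ is connected, of genus $g$, with $n$ ends. On the part $r\le4\rho$ of neck $j$ we use the coordinates $(s,\theta)$, where $r=\tau_j\cosh s$ and $s>0$ on the upper half.

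Extend $V$ over the necks so that it equals $\pm\del_t$ for $r\ge\rho'$, and equals the Euclidean normal $(-e^{i\theta},\sinh s)/\cosh s$ for $r\le\rho'/2$. In between we interpolate by $\chi_{\rho'/2}$; there the two fields differ by $O(\e/\rho')=O(\delta^{1/2})$. The surface $M[u]$ is $S[u_S+u]$ for $r\ge2\rho$. On the necks it is obtained by adding $uV$ to the coordinates $(x,t)$. We let $\cH(u)$ be $\cH_S(u_S+u)$ for $r\ge2\rho$, and $2(H(M[u])-1)$ in the boxes. These definitions agree where both apply. Put $\cL=D\cH(0)$.

The spaces $\cX(M)$ and $\cY(M)$ are normed as before on the ends. On the rest of $M$, we take the supremum of the local $C^{2,\alpha}$ norms of $u$, respectively of the local $C^{0,\alpha}$ norms of $r^2f$. These are computed on balls of radius comparable to $r$, rescaled to unit size. Finally, each neck carries three functions which are bounded in $\cY(M)$:
\[
Z_j^0=\Delta(1-\chi_\rho)\ \mbox{ on both halves},\qquad
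(Z_j^1,Z_j^2)=r^{-2}\chi(|s|)\,(\cos\theta,\sin\theta).
\]

\begin{lemma}\label{le:approx}
Let $\cL_0=\del_s^2+\del_\theta^2+2/\cosh^2s$. In the above norms:
\begin{enumerate}
\item[(i)] $\|D\cH(u)-\cL\|\le C\|u\|/\e$ whenever $\|u\|\le\e/C$;
\item[(ii)] $\cL=r^{-2}\cL_0+O_*(\delta^{1/2})$ on $\{r\le4\rho\}$, and $\cL=\cL_S+O_*(\delta^{1/2})$ on $\{r\ge\rho'\}$;
\item[(iii)] $\cH(0)=\sum_jm_jZ_j^0+O_*(\delta^5)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside the boxes, everything follows from Proposition~\ref{pr:outer}, since there $u_S=O(\e)$ and $\cL_Su_S=0$. Near a point of a box, dilate the coordinates by $1/r$. The surface, the field $V$ and the metric then have uniformly bounded derivatives. The rescaled mean curvature $rH$ is a smooth function of their $2$-jets and of the $2$-jet of $u/r$. So, in the local norms, the second differential of $\cH$ is $O(1/r)$ as long as $u/r$ is small. The same holds for $\cH_S$. This proves (i).

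On $\{r\le4\rho\}$ we have $t=O_*(\e)$, so the rescaled metric is within $O_*(r)$ of the Euclidean one. By (\ref{eq:match}), the rescaled surface is within $O_*(\e/\rho)=O_*(\delta)$ of the catenoid, and $V$ is within $O(\delta^{1/2})$ of the normal to the catenoid. The Euclidean Jacobi operator of $\cC_j$ is $r^{-2}\cL_0$. This proves the first part of (ii). On $\{r\ge\rho'\}$, we have $M=S[\tilde u]$ for a function $\tilde u$ whose local norms are $O_*(\e)$. Hence $\cL-\cL_S=O_*(\e/\rho')$, which is the second part.

We turn to (iii). For $r\ge2\rho$ we have $\cL_Su_S=0$, so the error is $O_*(\e^2/r)=O_*(\delta^5)$. Since $\cC_j$ is minimal for the Euclidean metric, on it we have $r^2(H-1)=O_*(r^2)=O_*(\delta^6)$ for $r\le2\rho$. For $\rho\le r\le2\rho$, the surface $M$ is $\cC_j$ displaced along $V$ by $(1-\chi_\rho)(m_j+O_*(\delta^5))$. There $\cC_j$ is, after rescaling, within $O(\delta)$ of a horizontal plane, so the linearized operator is $\Delta+O_*(\delta)$. The quadratic term is $O_*(\e^2/\rho)$. As $m_j=O_*(\e)$, we obtain $m_jZ^0_j+O_*(\delta^5)$.
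\end{proof}

\subsection{Linear analysis}

\begin{proposition}\label{pr:linear}
For small $\delta$ there are linear maps $G:\cY(M)\to\cX(M)$ and $\lambda_j^a:\cY(M)\to\R$, of norm $O_*(1)$, such that
\[
\cL\,Gf=f+\sum_j\sum_{a=0}^2\lambda_j^a(f)\,Z_j^a .
\]
\end{proposition}

\begin{proof}
Let $\|f\|=1$. We solve the equation, linearly in $f$, up to an error $O_*(\delta^{1/2})$. A Neumann series then removes the error.

\medskip\noindent
{\em Step 1: the necks.} For each $j$ we solve, on $\R\times S^1$,
\[
\cL_0w_j=r^2\big(\chi_\rho f+\lambda_j^1Z_j^1+\lambda_j^2Z_j^2\big).
\]
We choose $\lambda_j^1,\lambda_j^2=O(1)$ so that the right side is orthogonal to $e^{\pm i\theta}/\cosh s$. The right side is bounded, and $|s|=O(\log(1/\delta))$ on $\{r\le8\rho\}$, so its $L^2$ norm is $O_*(1)$.

On the Fourier modes of order at least $2$, we have $\cL_0\le-2$. On the modes $\pm1$, the operator $\cL_0:H^2\to L^2$ is self-adjoint and Fredholm, with kernel spanned by $e^{\pm i\theta}/\cosh s$. So on all these modes there is a unique solution orthogonal to the kernel, and its $H^2$ norm is $O_*(1)$. On the mode $0$ we solve with zero Cauchy data at $s=0$. The homogeneous solutions are $\tanh s$ and $1-s\tanh s$, so this solution grows at most polynomially in $s$. By Schauder estimates, $\|\chi_{2\rho}w_j\|=O_*(1)$.

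\medskip\noindent
{\em Step 2: the pieces.} The function
\[
\tilde f=f+\sum_j\Big(\lambda_j^1Z_j^1+\lambda_j^2Z_j^2-r^{-2}\cL_0(\chi_{2\rho}w_j)\Big)
\]
has norm $O_*(1)$ and vanishes for $r\le\rho$. Regard it as a function on the pieces, extended by $0$ over the discs $\{r\le\rho\}$, and let $v=\cR\tilde f$ on each piece. The $L^p$ norm of $\tilde f$ on the sheets is $O_*(\rho^{2/p-2})$. Since $p>1$ is arbitrary, (\ref{eq:Lp}) shows that $v=O_*(1)$, both uniformly on the sheets and in the $\cX$ norm outside the boxes. By Schauder estimates, its local norms on $\{r\ge\rho'\}$ are $O_*(1)$.

Let $v_\pm$ be the restrictions of $v$ to the two sheets at neck $j$. They solve $\cL_Sv_\pm=0$ for $r<\rho$. By interior estimates, the local norms of $v_\pm-v_\pm(\mathbf x_j)$ on $\{\rho'\le r\le2\rho'\}$ are $O_*(\rho'/\rho)=O_*(\delta^{1/2})$.

\medskip\noindent
{\em Step 3: extension over the necks.} Write $v_\pm(\mathbf x_j)=\lambda_j^0\pm b_j$. Let $\tilde v=v$ for $r\ge2\rho$, and on the two halves of neck $j$ let
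\[
\tilde v=(1-\chi_{\rho'})\big(v_\pm-v_\pm(\mathbf x_j)\big)+\lambda_j^0(1-\chi_\rho)+b_j\big(\chi_\rho\tanh s\pm(1-\chi_\rho)\big).
\]
Then $\|\tilde v\|=O_*(1)$. We apply $\cL$ to the three terms on $\{r\le4\rho\}$, using Lemma~\ref{le:approx}(ii) and neglecting errors $O_*(\delta^{1/2})$. By Step 2, the first term gives $\tilde f$. The second gives $\lambda_j^0Z_j^0$. The third gives $0$, because it differs from $b_j\tanh s$ by $O_*(\delta^2)$ and $\cL_0\tanh s=0$. Elsewhere, $\cL\tilde v=\tilde f+O_*(\delta^{1/2})$. So $\tilde v+\sum_j\chi_{2\rho}w_j$ is the required approximate solution.
\end{proof}

\subsection{The nonlinear problem}

\begin{proposition}\label{pr:nonlinear}
For small $\delta$ and all $\xi\in\cB$, there are $u\in\cX(M_\xi)$ and real numbers $\lambda_j^a$, all of size $O_*(\delta^5)$ and continuous in $\xi$, such that
\begin{equation}\label{eq:reduced}
\cH(u)=\sum_j\Big((m_j+\lambda_j^0)Z_j^0+\lambda_j^1Z_j^1+\lambda_j^2Z_j^2\Big).
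\end{equation}
\end{proposition}

\begin{proof}
Write $\cH(u)=\sum m_jZ_j^0+e+\cL u+{\cal Q}(u)$, where $e=O_*(\delta^5)$ and ${\cal Q}(0)=0$. It is enough to solve $f=-e-{\cal Q}(Gf)$ and to take $u=Gf$, $\lambda_j^a=\lambda_j^a(f)$. By Lemma~\ref{le:approx}(i), on the ball $\|f\|\le\delta^{9/2}$ the right side has norm $O_*(\delta^5)$ and Lipschitz constant $O_*(\delta^{1/2})$. So it has a unique fixed point there, and $f=O_*(\delta^5)$.

For fixed $\delta$, identify the surfaces $M_\xi$ by a smooth family of diffeomorphisms which are the identity outside the boxes, are translations in $x$ for $\rho'\le r\le4\rho$, and reparameterize $s$ for $r\le\rho'$. These extend to the cylinders and the pieces used in Proposition~\ref{pr:linear}. After pulling back, $\cH$ and all the linear problems solved there have coefficients which depend continuously on $\xi$ in the smooth topology. Hence $G$, the $\lambda_j^a$ and the fixed point are continuous in $\xi$.
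\end{proof}

\section{Balancing the necks}

We now choose $\xi$ so that the right side of (\ref{eq:reduced}) vanishes. Let $\Phi_{j,a}$ be the sum of the fluxes $\Phi_a^+$ and $\Phi_a^-$ of the upper and lower sheets of $M[u]$ over the circle $|x-\mathbf x_j|=r_0$. Put $\omega_a=\delta^3$ if the junction is degenerate and $a=1$, and $\omega_a=\delta^{3/2}$ in all other cases.

\begin{proposition}\label{pr:force}
For $a=1,2$,
\[
\Phi_{j,a}=-2\pi\tau_j\big(2E_{j,a}-\psi_a(\mathbf x_j)\big)+O_*\big(\delta^5\omega_a+\delta^{15/2}\big).
\]
\end{proposition}

\begin{proof}
We treat the lower sheet and write $F=F^-$ and $y=x-\mathbf x_j$. By (\ref{eq:fine}) and Proposition~\ref{pr:nonlinear}, near the circle this sheet is the graph of $\psi+w$, where
\begin{equation}\label{eq:w}
|w-w^0|+r_0|\nabla(w-w^0)|=O_*(\delta^5),\qquad
w^0=-\big(\tau_j\log|y|+c_j^-+E_j\cdot y\big).
\end{equation}
In particular $w=O_*(\delta^4)$ and $\nabla w=O(\delta^{5/2})$ on the circle. On the disc $|y|\le r_0$ we have
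\begin{equation}\label{eq:omega}
|\nabla\psi|\le C\delta^{3/2},\qquad|\psi_a|+r_0|\nabla\psi_a|\le C\omega_a,\qquad r_0^2|\Delta\psi_a|\le C\delta\,\omega_a .
\end{equation}
At a nondegenerate junction, this holds because $|x|=O(\delta^{3/2})$. At a degenerate one, it holds because $x_1=O(\delta)$, $x_2=O(\delta^{3/2})$, $\psi$ is even in each variable and $\psi_{11}(0)=O(\delta^2)$.

The large terms in the flux cancel, and we first remove them exactly. Put
\[
P=F_q(\psi,\nabla\psi),\qquad P'=F_q(\psi+w,\nabla\psi+\nabla w)-P .
\]
Since $\psi$ solves the Euler--Lagrange equation $F_t=\mathrm{div}\,P$, we have
\[
F(\psi+w,\nabla\psi+\nabla w)=F(\psi,\nabla\psi)+\mathrm{div}(wP)+T,
\]
where $T$ is the remainder after the first order Taylor expansion. Lemma~\ref{le:flux}, applied to a disc of $S_{i'}$, gives $\Phi_a^-(\psi)=0$. Also $\oint(\mathrm{div}\,U)\,\mathbf n_a=\oint\del_aU\cdot\mathbf n$ for any vector field $U$ defined near the circle, since the difference of the integrands is a tangential derivative. Taking $U=wP$, we find
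\[
\Phi_a^-(\psi+w)=\oint\Big(w\,\del_aP\cdot\mathbf n-\psi_a\,P'\cdot\mathbf n+T\,\mathbf n_a-w_a\,P'\cdot\mathbf n\Big).
\]
For bounded $t$ and $q$, we have $F_{qq}=I+O(|q|^2)$, $F_{tq}=O(|q|^3)$ and $F_{tt}=O(1)$. By (\ref{eq:omega}),
\[
\del_aP=\nabla\psi_a+O(\delta^3\omega_a/r_0),\qquad
P'=\nabla w+O_*(\delta^{11/2}),\qquad
T=\tfrac12|\nabla w|^2+O_*(\delta^8).
\]
These three remainders contribute $O_*(\delta^7\omega_a+\delta^{19/2})$ to the integral. By (\ref{eq:w}), replacing $w$ by $w^0$ then costs $O_*(\delta^5\omega_a)$ in the linear terms and $O_*(\delta^{15/2})$ in the quadratic ones. We are left with
\[
\oint\big(w^0\del_{\mathbf n}\psi_a-\psi_a\del_{\mathbf n}w^0\big)
+\oint\big(\tfrac12|\nabla w^0|^2\mathbf n_a-w^0_a\,\del_{\mathbf n}w^0\big).
\]
By Green's formula, the first integral is $2\pi\tau_j\psi_a(\mathbf x_j)+\int_{|y|<r_0}w^0\Delta\psi_a$, and the last term is $O_*(\delta^5\omega_a)$ by (\ref{eq:omega}). Since $\nabla w^0=-(\tau_j\mathbf n/r_0+E_j)$ on the circle, the second integral equals $-2\pi\tau_jE_{j,a}$.

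For the upper sheet the computation is the same, with $F^+$ in place of $F^-$, with $0$ in place of $\psi$, and with $w^0=\tau_j\log|y|+c_j^++E_j\cdot y$. It contributes another $-2\pi\tau_jE_{j,a}$, with no larger error.
\end{proof}

Define a continuous map $\cF_\delta$ on $\cB$, whose components at neck $j$ are
\[
\left(\frac{m_j+\lambda_j^0}{\e\log(1/\delta)}\ ,\ \ -\frac{\Phi_{j,1}}{2\pi\tau_j\delta^{d}}\ ,\ \ -\frac{\Phi_{j,2}}{2\pi\tau_j\delta^2}\right),
\]
where $d=3$ at a degenerate junction and $d=2$ otherwise. After these divisions, the error in Proposition~\ref{pr:force} is $O_*(\delta^{1/2})$ in every case. At a nondegenerate junction, $E_j=0$ and $\nabla\psi(\mathbf x_j)=\delta^2\,Q\,(X_j,Y_j)^T+o(\delta^2)$. At a degenerate one,
\[
E_{j,1}=\delta^3\sum_{k\sim j}\frac{\sigma_k}{X_j-X_k}+O(\delta^5),\qquad E_{j,2}=O(\delta^4).
\]
Together with (\ref{eq:taylor}) and (\ref{eq:m}), this shows that $\cF_\delta\to\cF_0$ uniformly on $\cB$. By Lemma~\ref{le:zero}, $\cF_0$ has degree $\pm1$ on $\cB$. So for small $\delta$, the map $\cF_\delta$ has a zero $\xi\in\cB$.

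For this $\xi$ we have $m_j+\lambda_j^0=0$. Applying Lemma~\ref{le:flux} to the part $r\le r_0$ of $M[u]$ about neck $j$, we also get
\[
\sum_{b=1}^2\lambda_j^b\int_{M[u]}Z_j^b\,\langle\del_a,\nu\rangle=0,\qquad a=1,2 .
\]
Since $u/\tau_j=O_*(\delta)$, the neck dilated by $1/\tau_j$ converges in $C^1$ on compact sets to the Euclidean catenoid. So the matrix of this system converges to $-\pi\int\chi(|s|)(\cosh s)^{-1}ds$ times the identity. Hence $\lambda_j^1=\lambda_j^2=0$, and (\ref{eq:reduced}) says that $\Sigma:=M[u]$ has mean curvature $1$. By elliptic regularity, $\Sigma$ is smooth.

\section{Embeddedness and the end of the proofs}

\begin{proposition}
For small $\delta$, the surface $\Sigma$ is properly embedded.
\end{proposition}

\begin{proof}
{\em The ends.} In its chart, the $i$-th end of $\Sigma$ is a graph
\[
t=\mu_i\log|x|+b_i+O(|x|^{-1/2}),\qquad|x|\ge R_0 .
\]
So it is proper and converges to $p_i$. Fix $R$ so large that the sets $U_i=\{|x|>R\}$ of the $n$ end charts are disjoint, and that each $U_i$ stays a definite distance from all of the pieces except the $i$-th end. The deformation is vertical on the ends and small on compact sets. So $\Sigma\cap U_i$ is a single graph.

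\medskip\noindent
{\em Outside the $U_i$ and the boxes.} Here $\Sigma$ consists of graphs of $C^1$ size $O(\e)$ over compact parts of the pieces. The pieces are embedded, and their mutual distances are at least $h\gg\e$. So there are no intersections, even where two pieces which do not form a junction become tangent in the limit.

\medskip\noindent
{\em In a box.} We have $m_j=-\lambda_j^0=O_*(\delta^5)$. So the part of $\Sigma$ in the cylinder $|x-\mathbf x_j|\le2\rho$ is obtained from $\cC_j$ by a displacement whose local norms are $O_*(\delta^5)=o(\tau_j)$. It is therefore embedded.

Outside these cylinders, $\Sigma$ consists of two graphs, whose difference is $u_++u_--\psi+O_*(\delta^5)$. Let $\mathbf x_j$ be the neck position nearest to $x$. Then $|x-\mathbf x_j|\ge\delta^3$, and $|x-\mathbf x_k|\ge\delta/C$ for $k\sim j$. By (\ref{eq:psi}) and (\ref{eq:rough}), the difference is at least
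\[
2\e\log(1/\delta)\Big(4-3\sigma_j-\sum_{k\sim j}\sigma_k\Big)-C\e .
\]
By (\ref{eq:m}), this equals $2\tau_j\log(1/\delta)+2m_j+O(\e)$, which is positive for small $\delta$.
\end{proof}

\noindent
{\bf Proof of Theorem~\ref{th:2}:} The Bryant surface $\Sigma$ is connected and properly embedded, hence complete. It has genus $g$ and $n$ ends, at $p_1,\dots,p_n$. By the theorem of \cite{CHR} recalled in the introduction, these ends are regular and asymptotic to ends of catenoid cousins. So $\Sigma\in{\cal M}^m_{g,(p_i)}$. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem~\ref{th:1}:} For $n\ge3$, use Theorem~\ref{th:2}. For $g=0$ and $n=1,2$, the horosphere and the catenoid cousins are examples. Conversely, let $n\le2$. By \cite{CHR}, the asymptotic boundary of a surface in ${\cal M}^u_{g,n}$ has at most two points. A properly embedded surface of constant mean curvature in $\HH^3$ with this property is a surface of revolution (\cite{dCL,LR}; see also \cite[Theorem 1.1]{RS}). Being connected and noncompact, it has genus $0$. \hfill$\Box$

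\begin{remark}
For $n=3$ the limit of our surfaces as $\delta\to0$ is the same for every genus: it is the union of $C_{\ell_*}$ and a horosphere touching it at one point, and all the handles collapse to that point. We do not address whether the surfaces are nondegenerate in the sense of \cite{PP}.
\end{remark}

\end{document}
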